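# Sharp sampling thresholds for Pauli pairs in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $|f|=|g|$ on $\Lambda\subset\mathbb R^d$ and $|\hat f|=|\hat g|$ on $\Gamma\subset\mathbb R^d$, and that these samples have Gaussian decay. We determine exactly which densities and decay rates force $|f|\equiv|g|$ and $|\hat f|\equiv|\hat g|$. The sets may be arbitrarily scattered, and the answer does not depend on $d$. This improves the main theorem of Ramos and Sousa and its sharp one-dimensional form due to Lysen. We also prove the Fourier uniqueness theorem of Kulikov, Nazarov and Sodin (for exponents $p=q=2$) and the discrete Hardy uncertainty principle with optimal constants in every dimension.

## 1. Introduction

Write $\hat f(\xi)=\int_{\mathbb R^d} f(x)e^{-2\pi i x\cdot\xi}\,dx$. Two functions form a *Pauli pair* if $|f|\equiv|g|$ and $|\hat f|\equiv|\hat g|$. Put
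$$\mathcal H^N=\{f\in L^2:\ |x|^Nf,\ |\xi|^N\hat f\in L^2\},$$
so that $\bigcap_N\mathcal H^N$ is the Schwartz space $\mathcal S$. Let $E(a,b)\subset\mathcal S$ be the class of functions with $|f(x)|\lesssim e^{-\pi a|x|^2}$ and $|\hat f(\xi)|\lesssim e^{-\pi b|\xi|^2}$.

The *covering density* of $\Lambda\subset\mathbb R^d$ is
$$D_0(\Lambda)=\Big(4\limsup_{|x|\to\infty}|x|\operatorname{dist}(x,\Lambda)\Big)^{-1}.$$
For a two-sided sequence in $\mathbb R$ it equals $\big(2\limsup|\lambda_j|(\lambda_{j+1}-\lambda_j)\big)^{-1}$. The union of spheres $S_s=\{x: s|x|^2\in\{1,2,\dots\}\}$ has $D_0(S_s)=s$.

### 1.1. Known results

Kulikov, Nazarov and Sodin [KNS] proved that if $d=1$ and $D_0(\Lambda)D_0(\Gamma)>1$, then the only $f\in\mathcal H^1$ with $f|_\Lambda=\hat f|_\Gamma=0$ is $f=0$. Adve [A] proved an analogue for discrete sets in $\mathbb R^d$, under a sufficiently large density constant.

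Ramos and Sousa [RS, Theorem 2] considered $f\in\mathcal H^1(\mathbb R)$ and $g\in E(A,A)$ with $|f|=|g|$ on $\Lambda$ and $|\hat f|=|\hat g|$ on $\Gamma$. They proved that $f,g$ form a Pauli pair if both covering densities exceed a constant depending on $A$. They extended this, with non-sharp constants, to unions of concentric spheres in $\mathbb R^d$ [RS, Theorem 4]. They left open the case of discrete sets in $\mathbb R^d$ [RS, §4.1].

Lysen [L1, L2] showed that for $d=1$ the best constant is
$$s_*(A)=\begin{cases}1/A,&0<A\le 1/\sqrt2,\\ 2\sqrt{1-A^2},&1/\sqrt2\le A\le\sqrt3/2,\\ 1,&A\ge\sqrt3/2.\end{cases}$$
The proof uses a one-dimensional theorem [L1] that transfers decay with rates $a,b$ from the samples to the whole line when $D_0(\Lambda)>\sqrt{a/b}$ and $D_0(\Gamma)>\sqrt{b/a}$. That theorem also gives a sharp discrete Hardy principle on $\mathbb R$. Lysen's papers further treat non-Gaussian weights and "weak" Pauli pairs, which we do not consider.

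### 1.2. New results

We use a density $D(\Lambda)$, defined in Section 2, with the following properties.

- $D(\Lambda)\ge D_0(\Lambda)$ for every $\Lambda\subset\mathbb R^d$. The reader may therefore replace $D$ by $D_0$ in the hypotheses below.
- For $d=1$, $D(\Lambda)$ is at least the lower Beurling density of any uniformly discrete subset of $\{\lambda|\lambda|:\lambda\in\Lambda\}$.

Suppose $D(\Lambda)D(\Gamma)>1$. We call $f$ *admissible* in either of the following cases.

- **(R1)** $f\in\mathcal H^N$, where $N=N(\Lambda,\Gamma)>d/2$ is the integer in Proposition 3.2. In particular, every Schwartz function is admissible.
- **(R2)** $f\in\mathcal H^1$, $D_0(\Lambda)D_0(\Gamma)>1$, and either $d=1$ or both sets are unions of spheres centred at $0$. Values on spheres are understood as traces.

Case (R2) covers the regularity assumed in [RS] and [L2]. Define
$$\Theta(u)=\begin{cases}1,&0<u\le\frac12,\\[2pt] 2\sqrt{u(1-u)},&\frac12\le u\le\frac{2+\sqrt3}4,\\[2pt] \frac12,&u\ge\frac{2+\sqrt3}4.\end{cases}$$
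We assume decay only for the samples:
$$|f(\lambda)|\lesssim e^{-\pi a|\lambda|^2}\quad(\lambda\in\Lambda),\qquad |\hat f(\gamma)|\lesssim e^{-\pi b|\gamma|^2}\quad(\gamma\in\Gamma).\tag{1}$$

**Theorem 1.** *Let $d\ge1$ and $a,b,s,t>0$, and consider the condition*
$$st>1\qquad\text{and}\qquad\min(bs,\,at)>\Theta(ab).\tag{2}$$

*(I) Assume (2), and let $\Lambda,\Gamma\subset\mathbb R^d$ be any sets with $D(\Lambda)\ge s$ and $D(\Gamma)\ge t$. Let $f,g$ be admissible, with $|f|=|g|$ on $\Lambda$ and $|\hat f|=|\hat g|$ on $\Gamma$. If (1) holds, then $f,g$ form a Pauli pair.*

*(II) If (2) fails, there are discrete sets with $D_0(\Lambda)\ge s$ and $D_0(\Gamma)\ge t$, and functions $f,g\in\mathcal S$, for which (1) and the two sampled identities hold but $f,g$ do not form a Pauli pair. The sets can also be taken to be unions of centred spheres. If $st\le1$ or $ab\le\frac{2+\sqrt3}4$, one can take $g\in E(a,b)$.*

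For $a=b=A$ and $s=t$, condition (2) reads $s>s_*(A)$. When it fails, either $s\le1$ or $A^2<3/4$. This gives the following statement in the setting of [RS].

**Corollary 2.** *Let $d\geq1$, and let $D(\Lambda)$ and $D(\Gamma)$ exceed $s_*(A)$. If $f$ is admissible, $g\in E(A,A)$, $|f|=|g|$ on $\Lambda$ and $|\hat f|=|\hat g|$ on $\Gamma$, then $f,g$ form a Pauli pair. In every dimension this fails if one assumes only $D_0(\Lambda),D_0(\Gamma)\ge s_*(A)$, even for Schwartz functions.*

Theorem 1 goes beyond the results of §1.1 in four ways.

1. It solves the discrete problem in $\mathbb R^d$, with optimal constants. For $d\ge2$ the constants are new even for spheres.
2. It gives the exact region for all four parameters, including the boundary cases. One set may have density below Lysen's threshold: for example, $a=b=0.95$, $s=2/3$, $t=2$ satisfies (2). The third branch of $\Theta$ is an obstruction that is invisible in the symmetric problem.
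3. For $d=1$, under (R1), a bound on every gap is replaced by an averaged density. The quantity $\limsup|\lambda_j|(\lambda_{j+1}-\lambda_j)$ may be arbitrarily large.
4. Neither function is assumed to have Gaussian decay away from the samples.

The proof rests on the following linear theorem. Put $\Theta_-(u)=\sqrt{u(1-u)}$ for $u\le\frac12$ and $\Theta_-(u)=\frac12$ for $u\ge\frac12$.

**Theorem 3.** *Let $\Lambda,\Gamma\subset\mathbb R^d$ satisfy $D(\Lambda)\ge s$ and $D(\Gamma)\ge t$, where $s,t>0$ and $st>1$. Let $f$ be admissible.*

*(a) If $f|_\Lambda=0$ and $\hat f|_\Gamma=0$, then $f=0$.*

*(b) If (1) holds and $\min(bs,at)>\Theta_-(ab)$, then $f\in E(a',b')$ for all $0<a'<a$ and $0<b'<b$.*

*(c) If (1) holds, $ab\ge1$ and $\min(bs,at)>\frac12$, then $f=ce^{-\pi a|x|^2}$, with $c=0$ when $ab>1$.*

The examples in Section 6 show, in every dimension, that $st>1$ cannot be weakened to $st\ge1$. They also show that the bound $\min(bs,at)>\frac12$ in (c) is optimal.

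### 1.3. Method and credit

The general plan is that of [KNS] and [RS]: first prove some Gaussian decay, then use entire functions. The auxiliary function $H$ in Section 5 comes from [RS]. A one-dimensional form of Proposition 4.3 underlies [L2], where it is obtained by counting zeros.

Zero counting does not apply to scattered sets in $\mathbb R^d$. We instead magnify by a factor $|x|$ near suitable points $x$ and use Beurling's method of weak limits [B2]. The sharp constant comes from a Phragmén–Lindelöf argument on complex conics (Lemma 4.1).

The counterexamples use the parity device of [L2] and a modular integral of the type introduced in [RV].

**Conventions.** For $z=x+iy\in\mathbb C^d$ we write $z^2=\sum z_j^2$ and $|z|^2=|x|^2+|y|^2$. Balls $B(x,r)\subset\mathbb R^d$ are open, and the supremum of a nonnegative function over the empty set is $0$.

## 2. The sampling density

For $\sigma\ge0$, let $\mathcal B_\sigma$ be the space of entire functions on $\mathbb C^d$ with $|F(x+iy)|\lesssim e^{2\pi\sigma|y|}$. A *blow-up* of $\Lambda$ is a set
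$$L=\Big\{y\in\mathbb R^d:\ \liminf_{n\to\infty}\operatorname{dist}\big(y,\,|x_n|(\Lambda-x_n)\big)=0\Big\},$$
where $x_n\in\mathbb R^d$ and $|x_n|\to\infty$. Define
$$D(\Lambda)=\inf\{\sigma\ge0:\ \text{some nonzero }F\in\mathcal B_\sigma\text{ vanishes on some blow-up of }\Lambda\},$$
with $\inf\emptyset=\infty$. Bounded sets have $D=0$.

We use this definition through the following immediate consequence.

**(★)** *Let $|x_n|\to\infty$, and let $F_n\to F$ locally uniformly, with $0\ne F\in\mathcal B_\sigma$. Suppose that, for each $K$, the supremum of $|F_n|$ over $|x_n|(\Lambda-x_n)\cap B(0,K)$ tends to $0$. Then $D(\Lambda)\le\sigma$.*

For real $c\neq0$ we have $D(c\Lambda)=c^{-2}D(\Lambda)$, and likewise for $D_0$. Replacing $f$ by $f(\cdot/c)$ thus changes $(a,b,s,t)$ to $(a/c^2,bc^2,s/c^2,tc^2)$. This preserves $ab$, $st$, $bs$ and $at$. We may also exchange the roles of $f$ and $\hat f$.

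**Lemma 2.1.**

*(a) $D(\Lambda)\ge D_0(\Lambda)$.*

*(b) If $d=1$ and $\Sigma\subset\{\lambda|\lambda|:\lambda\in\Lambda\}$ is uniformly discrete, then*
$$D(\Lambda)\ge D^-(\Sigma):=\liminf_{r\to\infty}\ \inf_{u\in\mathbb R}\frac{\#(\Sigma\cap[u,u+r])}r.$$

*(c) The set $\Lambda_\delta=\{\delta|m|^{-1/2}m: m\in\mathbb Z^d\setminus\{0\}\}$ has $D(\Lambda_\delta)\ge1/(2\delta^2)$.*

*Proof.* Let $L$ be the blow-up along $(x_n)$, and let $0\neq F\in\mathcal B_\sigma$ vanish on $L$.

(a) We may assume that $\rho=\limsup|x|\operatorname{dist}(x,\Lambda)$ is finite. For fixed $y$, the point $x_n+y/|x_n|$ is within $(\rho+o(1))/|x_n|$ of $\Lambda$. Hence $L$ meets every closed ball of radius $\rho$. Beurling's covering theorem ([B1]; see also [OU, §4]) states that no nonzero function in $\mathcal B_\sigma$ vanishes on such a set if $4\sigma\rho<1$. So $\sigma\ge D_0(\Lambda)$.

(b) If $\lambda=x_n+y/|x_n|$ with $y$ bounded, then $\lambda|\lambda|=x_n|x_n|+2y+o(1)$. Fix $D'<D^-(\Sigma)$. For each large $r$ and all large $n$, the set $|x_n|(\Lambda-x_n)\cap[-r,r]$ therefore contains at least $4D'r$ points, with separation bounded below independently of $n$. So $L\cap[-r,r]$ has at least $4D'r$ points. Let $n_F(u)$ be the number of zeros of $F$ in $|z|\le u$. Jensen's formula gives
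$$\int_1^r\frac{n_F(u)}u\,du\le4\sigma r+O(1).\tag{3}$$
Hence $\sigma\ge D'$.

(c) Let $\phi(u)=\delta|u|^{-1/2}u$ and write $x_n=\phi(u_n)$. Along a subsequence, $u_n/|u_n|\to\omega$ and $u_n\to u_\infty$ modulo $\mathbb Z^d$. Locally uniformly in $h$,
$$|x_n|\big(\phi(u_n+h)-\phi(u_n)\big)\to Jh,\qquad J=\delta^2\big(I-\tfrac12\omega\omega^{T}\big).$$
Thus $F(J(\cdot-u_\infty))$ is a nonzero function in $\mathcal B_{\sigma\delta^2}$ that vanishes on $\mathbb Z^d$. Applying (3) one variable at a time shows that $\sigma\delta^2\ge\frac12$. ∎

For example, take $\{\lambda|\lambda|:\lambda\in\Lambda\}=m\mathbb Z+\{0,\frac1k,\dots,\frac{k-1}k\}$ with integers $m,k\ge2$. Then $D(\Lambda)\ge k/m$, whereas $D_0(\Lambda)\le1/(m-1)$.

Sets of the type in (c) are considered in [A] for sufficiently small $\delta$. By Theorem 3(a), $(\Lambda_\delta,\Lambda_\delta)$ is a uniqueness pair for $\mathcal S(\mathbb R^d)$ whenever $\delta<1/\sqrt2$, in every dimension.

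## 3. From samples to some Gaussian decay

Fix an integer $k>d/2$.

**Lemma 3.1.** *Let $0<\sigma<D(\Lambda)$. There are $C,R_0$ such that, for all $R\ge R_0$ and $u\in H^k(\mathbb R^d)$,*
$$\|u\|_2^2\le C\Big(\int_{|x|\le R}|u|^2+\int_{|\xi|\ge\sigma R}\Big(\frac{|\xi|}R\Big)^{2k}|\hat u|^2+\int_{|x|\ge R}\ \sup_{\Lambda\cap B(x,1)}|u|^2\,dx\Big).\tag{4}$$

*Proof.* Choose $\sigma'\in(\sigma,D(\Lambda))$ and $\psi\in\mathcal S$ with $\psi(0)=1$ and $\operatorname{supp}\hat\psi\subset B(0,\sigma'-\sigma)$. We claim that there is $K\ge1$ such that
$$|v(x)|^2\le\frac1{2\|\psi\|_2^2}\int|\psi(y)\,v(x+y/R)|^2\,dy+K\sup_{\Lambda\cap B(x,K/R)}|v|^2\tag{5}$$
whenever $|x|\ge R\ge K$ and $v\in L^2$ has spectrum in $\{|\xi|\le\sigma R\}$.

Suppose not. For $K=n$, take a counterexample $x_n,R_n,v_n$, normalized by $v_n(x_n)=1$. The functions
$$G_n(y)=\psi(y)\,v_n(x_n+y/R_n)$$
are bounded in $L^2$ and have spectrum in $\{|\xi|\le\sigma'\}$. By Cauchy–Schwarz, $|G_n(z)|\le Ce^{2\pi\sigma'|\operatorname{Im}z|}$ uniformly in $n$. Along a subsequence, $G_n\to G\in\mathcal B_{\sigma'}$ locally uniformly, with $G(0)=1$, and $\theta_n:=R_n/|x_n|\to\theta\in[0,1]$.

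The function $F_n(y)=G_n(\theta_ny)=\psi(\theta_ny)\,v_n(x_n+y/|x_n|)$ is bounded by $\|\psi\|_\infty n^{-1/2}$ on $|x_n|(\Lambda-x_n)\cap B(0,n)$. The limit $G(\theta\,\cdot)$ lies in $\mathcal B_{\sigma'}$ and equals $1$ at the origin. By (★), $D(\Lambda)\le\sigma'$. This contradiction proves (5).

Integrate (5) over $|x|\ge R$. The first term on the right contributes at most $\frac12\|v\|_2^2$, so
$$\|v\|_2^2\le2\int_{|x|\le R}|v|^2+2K\int_{|x|\ge R}\ \sup_{\Lambda\cap B(x,K/R)}|v|^2\,dx.\tag{6}$$
Now write $u=v+w$ with $\hat v=\hat u\,1_{\{|\xi|\le\sigma R\}}$. The Sobolev inequality on balls of radius $K/R$, integrated over the centres, gives
$$\|w\|_2^2+\int_{\mathbb R^d}\sup_{B(x,K/R)}|w|^2\,dx\le C\sum_{|\nu|\le k}R^{-2|\nu|}\|\partial^\nu w\|_2^2\le C\int_{|\xi|\ge\sigma R}\Big(\frac{|\xi|}R\Big)^{2k}|\hat u|^2.$$
Insert $|v|^2\le2|u|^2+2|w|^2$ on the right of (6). Since $K/R\le1$, we obtain (4). ∎

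For $f\in L^2$, define the tail
$$T(r)=\int_{|x|\ge r}|f|^2+\int_{|\xi|\ge r}|\hat f|^2.$$

**Proposition 3.2.** *Let $D(\Lambda)D(\Gamma)>1$. There is an integer $N=N(\Lambda,\Gamma)>d/2$ with the following property. If $f\in\mathcal H^N$ satisfies (1) for some $a,b>0$, then $f\in E(c,c)$ for some $c>0$.*

*Proof.* After a dilation, both densities exceed $q^3$ for some $q>1$. Below, $C_0$ and $C_1$ are independent of $f$, $N$ and $R$. The constant $c>0$ and the constants in $O(\cdot)$ may depend on $f$.

Let $\varphi(x)=e^{-\pi|x|^2}$ and, for large $R$, put $\chi=1_{\{|x|\ge qR\}}*\varphi$. Then:

- $0\le\chi\le1$, and each derivative of $\chi$ is bounded uniformly in $R$;
- $\chi=O(e^{-cR^2})$ on $|x|\le R$;
- $\chi(x)\ge\frac12$ for $|x|\ge qR$, because $\{|y|\ge qR\}$ contains a half-space with $x$ on its boundary.

Apply (4) with $\sigma=q^3$ and $u=\chi f$. The first term on the right is $O(e^{-cR^2})$, and by (1) so is the third.

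For the second term, write $f=f_1+f_2$ with $\hat f_1=\hat f\,1_{\{|\xi|<q^2R\}}$. By Leibniz's rule,
$$\big\||\xi|^k\widehat{\chi f_2}\big\|_2\lesssim\|f_2\|_{H^k}\lesssim\big\||\xi|^k\hat f_2\big\|_2,$$
with constants depending only on $d$ and $k$. Since $1-\chi=1_{B(0,qR)}*\varphi$, for $|\xi|\ge q^3R$ we have
$$|\widehat{\chi f_1}(\xi)|=\big|\big((\widehat{1_{B(0,qR)}}\,\varphi)*\hat f_1\big)(\xi)\big|\lesssim R^{3d/2}\|f\|_2\,e^{-\pi(1-1/q)^2|\xi|^2}.$$
Combining these estimates gives
$$\int_{|x|\ge qR}|f|^2\le C_0\int_{|\xi|\ge q^2R}\Big(\frac{|\xi|}R\Big)^{2k}|\hat f|^2+O(e^{-cR^2}).$$

Add the corresponding inequality with $f$ and $\hat f$ exchanged, put $r=qR$, and split the integrals into annuli. For large $r$,
$$T(r)\le C_1\sum_{j\ge1}q^{2kj}\,T(q^jr)+O(e^{-cr^2}).$$
Choose $N>k$ so that $C_1\sum_{j\ge1}q^{-2(N-k)j}\le\frac12$. For $f\in\mathcal H^N$, the quantity $M(r)=\sup_{r'\ge r}(r')^{2N}T(r')$ is finite, and the last inequality gives
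$$M(r)\le\tfrac12M(r)+O(e^{-cr^2/2}).$$
Hence $T(r)=O(e^{-cr^2/2})$.

In particular $(1+|\xi|)\hat f\in L^1$, so $f$ is bounded and Lipschitz. Therefore, for $|x|\geq 1$,
$$|f(x)|^{d+2}\lesssim\int_{B(x,1)}|f|^2\le T(|x|-1).$$
The same argument applies to $\hat f$. ∎

The next lemma reduces (R2) to (R1). Statements of this kind appear in [KNS] and [RS]; we include a proof.

**Lemma 3.3.** *If (R2) and (1) hold, then $f\in\mathcal S$.*

*Proof.* After a dilation, both covering densities exceed some $D'>q^2$, with $q>1$. Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ on $|x|\le1/q$, and $\chi=1$ on $|x|\ge1$. Put $\chi_R=\chi(\cdot/R)$ and $u=\chi_Rf$.

Each ray from the origin meets $\Lambda$ at radii $r_j\uparrow\infty$ with $r_{j+1}-r_j\le1/(2D'r_j)$. For $d\ge2$ the radii can be chosen independently of the ray. On an interval $I$, Wirtinger's inequality, applied after subtracting the linear interpolant, gives
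$$\|h\|_{L^2(I)}\le\frac{|I|}\pi\|h'\|_{L^2(I)}+|I|^{1/2}\max_{\partial I}|h|.$$
Apply this to $u$ on each $[r_j,r_{j+1}]$. Square, using $(X+Y)^2\le(1+\varepsilon)X^2+C_\varepsilon Y^2$, multiply by $r_j^{d+1}$, sum in $j$, and integrate over directions. Since $r_{j+1}/r_j\to1$, (1) and Plancherel give, for large $R$,
$$q^4\int|x|^2|u|^2\le\int|\xi|^2|\hat u|^2+O(R^{-\infty}).\tag{7}$$

Let $w(x)$ equal $0$ for $|x|\le1$, equal $\sqrt{|x|^2-1}$ for $|x|\ge q$, and interpolate linearly in $|x|$ in between. Put $w_R=Rw(\cdot/R)$. These functions are uniformly Lipschitz, and
$$|x|^2-q^2R^2\le w_R^2\le(|x|^2-R^2)_+.$$
In particular $(q^4|x|^2-q^2R^2)\chi_R^2\ge q^4w_R^2$. Subtracting $q^2R^2\|u\|_2^2$ from both sides of (7), we get
$$q^2\|w_Rf\|_2\le\|w_R\hat u\|_2+O(R^{-\infty}).$$

We have $\hat u=\hat f-\phi_R*\hat f$, where $\phi_R=R^d\phi(R\,\cdot)$ and $\phi=\widehat{1-\chi}\in\mathcal S$. Hence
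$$(w_R\hat u)(\xi)=\big[w_R\hat f-\phi_R*(w_R\hat f)\big](\xi)-\int\phi_R(\eta)\big(w_R(\xi)-w_R(\xi-\eta)\big)\hat f(\xi-\eta)\,d\eta.$$
The bracket has $L^2$ norm at most $\|w_R\hat f\|_2$, because $|\chi_R|\le1$. The difference $w_R(\xi)-w_R(\xi-\eta)$ is $O(|\eta|)$, and it vanishes unless $|\eta|\ge R/2$ or $|\xi-\eta|\ge R/2$. By Minkowski's inequality,
$$q^2\|w_Rf\|_2\le\|w_R\hat f\|_2+CR^{-1}T(R/2)^{1/2}+O(R^{-\infty}).$$

Add the symmetric inequality. The weighted norms are finite because $f\in\mathcal H^1$, so those on the right can be absorbed. Since $w_R\ge R$ on $|x|\ge2R$,
$$T(2R)\le CR^{-4}\,T(R/2)+O(R^{-\infty}).$$
By iteration, $T$ decays faster than every power. Thus $f\in\mathcal S$. ∎

## 4. A sharp density bound for entire functions

The first lemma bounds growth off $\mathbb R^d$ with the same constant for every angle between $x$ and $y$. This is why the thresholds do not depend on the dimension.

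**Lemma 4.1.** *Let $0<\alpha<\beta$ and $\kappa=\sqrt{\alpha(\beta-\alpha)}$. Let $F$ be entire on $\mathbb C^d$, with*
$$|F(x)|\le Ce^{-\pi\alpha|x|^2},\qquad|F(x+iy)|\le Ce^{\pi\beta|y|^2}\qquad(x,y\in\mathbb R^d).\tag{8}$$
*Then, for $z=x+iy$ with $\beta|y|^2\le\alpha|z|^2$,*
$$|F(z)e^{\pi\alpha z^2}|\le Ce^{2\pi\kappa|x||y|}.$$

*Proof.* Define $\theta_0\in(0,\pi/2)$ by $\sin^2\theta_0=\alpha/\beta$, so that $\kappa=\beta\sin\theta_0\cos\theta_0$. We may assume $y\ne0$. Write $x=p\cos\theta_1$ and $y=p'\sin\theta_1$, where $|p|=|p'|=|z|$ and $0<\theta_1\le\theta_0$.

The real vectors $v_\pm=(p\pm p')/2$ are orthogonal. Consider the holomorphic curve
$$Z(\zeta)=e^\zeta v_++e^{-\zeta}v_-,\qquad\zeta=\tau+i\theta,\quad 0\le\theta\le\theta_0.$$
It satisfies $Z(i\theta_1)=z$. Put $Q=e^{2\tau}|v_+|^2+e^{-2\tau}|v_-|^2$. By orthogonality,
$$|\operatorname{Re}Z|^2=Q\cos^2\theta,\qquad|\operatorname{Im}Z|^2=Q\sin^2\theta.$$
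It follows that
$$2|\operatorname{Re}Z||\operatorname{Im}Z|=Q\sin2\theta=\operatorname{Im}\big(|v_+|^2e^{2\zeta}-|v_-|^2e^{-2\zeta}\big)$$
is harmonic. Hence
$$h(\zeta)=\log\big|F(Z)e^{\pi\alpha Z^2}\big|-\pi\kappa Q\sin2\theta-\log C$$
is subharmonic, or identically $-\infty$.

On $\theta=0$, the first bound in (8) gives $h\le0$. On $\theta=\theta_0$, the second gives
$$h\le\pi Q\big(\beta\sin^2\theta_0+\alpha\cos2\theta_0-\kappa\sin2\theta_0\big)=0.$$
In the strip we have $h\le C'e^{2|\tau|}$, and $2<\pi/\theta_0$. The Phragmén–Lindelöf principle gives $h(i\theta_1)\le0$, which is the assertion. ∎

Suppose that (8) holds with $\alpha=\beta$. Applying the lemma with $\alpha\uparrow\beta$ shows that $Fe^{\pi\beta z^2}$ is bounded. By Liouville's theorem we recover Hardy's theorem in the form
$$\text{(8) with }\alpha=\beta\quad\Longrightarrow\quad F=ce^{-\pi\beta z^2}.\tag{9}$$

**Lemma 4.2.** *Let $\kappa\ge0$ and $c>0$. Let $x_n\in\mathbb R^d$ with $R_n=|x_n|\to\infty$. Suppose that entire functions $\Phi_n$ satisfy:*

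*(i) $|\Phi_n|\le|\Phi_n(x_n)|=1$ on $\mathbb R^d$;*

*(ii) $\log|\Phi_n(x+iy)|\le2\pi\kappa|x||y|+\pi|y|^2+\eta_nR_n^2$ for $|x+iy-x_n|\le cR_n$, where $0\le\eta_n\to0$;*

*(iii) $\sup_{\Lambda\cap B(x_n,1)}|\Phi_n|\to0$.*

*Then $D(\Lambda)\le\kappa$.*

*Proof.* Fix $0<\varepsilon<c/2$ and put $\kappa_\varepsilon=\kappa(1+2\varepsilon)+\varepsilon$. Let $x$ be real with $|x-x_n|\le\varepsilon R_n$, and let $\omega$ be a real unit vector. On the half-disc $|\zeta|\le\varepsilon R_n$, $\operatorname{Im}\zeta\ge0$, consider the subharmonic function
$$\log|\Phi_n(x+\zeta\omega)|-2\pi\kappa_\varepsilon R_n\operatorname{Im}\zeta.$$
It is at most $0$ on the diameter by (i), and at most $\eta_nR_n^2$ on the arc by (ii). The harmonic measure of the arc at the point $ih$ is
$$\frac4\pi\arctan\frac h{\varepsilon R_n}\le\frac{2h}{\varepsilon R_n}.$$
Consequently $F_n(z)=\Phi_n(x_n+z/R_n)$ satisfies
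$$\log|F_n(z)|\le\big(2\pi\kappa_\varepsilon+2\eta_n/\varepsilon\big)|\operatorname{Im}z|\qquad(|z|<\varepsilon R_n^2).$$
By Montel's theorem, a subsequence converges locally uniformly to some $F\in\mathcal B_{\kappa_\varepsilon}$ with $|F(0)|=1$. By (iii) and (★), $D(\Lambda)\le\kappa_\varepsilon$. Let $\varepsilon\to0$. ∎

For an unbounded set $X\subset\mathbb R^d$, define
$$\operatorname{rate}_X(F)=\liminf_{x\in X,\ |x|\to\infty}\frac{-\log|F(x)|}{\pi|x|^2},\qquad\operatorname{rate}(F)=\operatorname{rate}_{\mathbb R^d}(F).$$
Say that an entire function $F$ has *growth* $\beta\ge0$ if $|F(x+iy)|\le C_\varepsilon e^{\pi(\beta+\varepsilon)|y|^2}$ for every $\varepsilon>0$. Fourier inversion and completing the square show that
$$f\in\mathcal S,\quad\operatorname{rate}(\hat f)\ge b>0\quad\Longrightarrow\quad f\text{ is entire of growth }1/b.\tag{10}$$
This includes $b=\infty$, with $1/\infty=0$.

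**Proposition 4.3.** *Let $F\not\equiv0$ have growth $\beta$, and suppose $\alpha:=\operatorname{rate}(F)>0$. Then $\alpha\le\beta$. If moreover $\operatorname{rate}_\Lambda(F)>\alpha$, then*
$$D(\Lambda)^2\le\alpha(\beta-\alpha).$$

*Proof.* If $\beta<\beta'<\alpha$, then (9) gives $F=ce^{-\pi\beta'z^2}$ with $c\ne0$. This contradicts $\operatorname{rate}(F)=\alpha$. So $\alpha\le\beta$.

Put $G=Fe^{\pi\alpha z^2}$ and $\kappa=\sqrt{\alpha(\beta-\alpha)}$. Lemma 4.1, applied with $\alpha-\varepsilon$ and $\beta+\varepsilon$ for arbitrarily small $\varepsilon$, gives
$$\log|G(z)|\le2\pi\kappa|x||y|+o(|z|^2)\quad\text{as }|z|\to\infty\text{ in the cone }2\beta|y|^2\le\alpha|z|^2.\tag{11}$$

By the definition of $\alpha$, there are real $p_n$ with $|p_n|\to\infty$ and $\log|G(p_n)|=o(|p_n|^2)$. By (11), the function $|G(x)|e^{-\pi|x-p_n|^2}$ attains its maximum $m_n\ge|G(p_n)|$ over $\mathbb R^d$ at some point $x_n$. For every $\varepsilon>0$,
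$$\pi|x_n-p_n|^2\le\log|G(x_n)|-\log|G(p_n)|\le\varepsilon|x_n|^2+C_\varepsilon+o(|p_n|^2).$$
Thus $|x_n-p_n|=o(|p_n|)$. In particular $R_n=|x_n|\to\infty$ and $-\log m_n\le o(R_n^2)$.

We apply Lemma 4.2 to
$$\Phi_n(z)=m_n^{-1}G(z)e^{-\pi(z-p_n)^2}.$$
Condition (i) holds by construction. For small $c$, the ball $|z-x_n|\le cR_n$ lies in the cone in (11). Since $|e^{-\pi(z-p_n)^2}|\le e^{\pi|y|^2}$, condition (ii) follows. Finally, $\operatorname{rate}_\Lambda(F)>\alpha$ gives $|G(\lambda)|\le e^{-c'|\lambda|^2}$ for some $c'>0$ and all large $\lambda\in\Lambda$. This implies (iii). Hence $D(\Lambda)\le\kappa$. ∎

## 5. Proofs of the positive results

### Proof of Theorem 3

Suppose that $f\ne0$ satisfies (1). In part (a), (1) holds for all $a,b$. By Lemma 3.3 and Proposition 3.2, $f\in\mathcal S$ and the numbers
$$a_0=\operatorname{rate}(f),\qquad b_0=\operatorname{rate}(\hat f)$$
are positive. By (10) and Proposition 4.3, both are finite, $a_0b_0\le1$, and
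$$\begin{aligned}\operatorname{rate}_\Lambda(f)>a_0\ &\Longrightarrow\ s^2\le a_0(1/b_0-a_0),\\ \operatorname{rate}_\Gamma(\hat f)>b_0\ &\Longrightarrow\ t^2\le b_0(1/a_0-b_0).\end{aligned}\tag{12}$$
The two premises cannot both hold, since together they give $st\le1-a_0b_0<1$.

**(a)** Both sampled rates are infinite, so both premises hold. This contradiction shows that $f=0$.

**(b)** One of the premises fails, so $a_0\ge a$ or $b_0\ge b$. By symmetry, assume $b_0\ge b$. If $a_0<a$, then (12) gives $s^2\le a_0(1/b-a_0)$. Hence
$$(bs)^2\le a_0b\,(1-a_0b)\le\Theta_-(ab)^2,$$
contrary to the hypothesis. So $a_0\ge a$ and $b_0\ge b$, which proves (b).

**(c)** Part (b) gives $ab\le a_0b_0\le1$. So $f\ne0$ forces $ab=1$. After a dilation, $a=b=a_0=b_0=1$.

Put $G=fe^{\pi z^2}$, and apply Lemma 4.1 with $\alpha=1-\varepsilon$ and $\beta=1+\varepsilon$. In the cone of that lemma,
$$\log|G(z)|\le C_\varepsilon+\pi(\varepsilon+\sqrt{2\varepsilon})|z|^2.$$
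Outside the cone we have $|x|^2\le2\varepsilon|z|^2$, and (10) gives
$$\log|G(z)|\le C_\varepsilon+\pi|x|^2+\pi\varepsilon|y|^2\le C_\varepsilon+3\pi\varepsilon|z|^2.$$
Thus $\log|G(z)|\le o(|z|^2)$ on $\mathbb C^d$. By (1), $G$ is bounded on $\Lambda$.

Suppose that $G$ is unbounded on $\mathbb R^d$. Let $m_n$ be the maximum of $|G(x)|e^{-|x|^2/n}$ over $\mathbb R^d$, attained at $x_n$. Then $m_n\to\infty$, and hence $|x_n|\to\infty$. The functions $\Phi_n=m_n^{-1}Ge^{-z^2/n}$ satisfy the hypotheses of Lemma 4.2 with $\kappa=0$. This gives $D(\Lambda)=0$, a contradiction.

Therefore $|f(x)|\lesssim e^{-\pi|x|^2}$. The same bound holds for $\hat f$, so $|f(x+iy)|\lesssim e^{\pi|y|^2}$. Now (9) gives $f=ce^{-\pi|x|^2}$. ∎

### Proof of Theorem 1(I)

Both $f$ and $g$ satisfy (1), and $\Theta\ge\frac12\ge\Theta_-$. By Theorem 3(b), $f$ and $g$ have rate at least $a$, and their Fourier transforms have rate at least $b$. By (10), the function
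$$H(z)=f(z)\overline{f(\bar z)}-g(z)\overline{g(\bar z)}$$
is entire of growth $2/b$. It vanishes on $\Lambda$, and $\alpha:=\operatorname{rate}(H)\ge2a$.

Suppose $H\not\equiv0$. Proposition 4.3 gives $\alpha\le2/b$ and $s^2\le\alpha(2/b-\alpha)$. With $v=\alpha b/2$, we have $ab\le v\le1$ and
$$bs\le2\sqrt{v(1-v)}\le\Theta(ab).$$
This contradicts (2). So $H\equiv0$, that is, $|f|\equiv|g|$. Exchanging space and frequency gives $|\hat f|\equiv|\hat g|$. ∎

## 6. Sharpness: proof of Theorem 1(II)

We construct examples in which $\Lambda$ and $\Gamma$ are unions of spheres. Replacing each sphere of radius $r$ by a finite $r^{-2}$-net in it gives discrete sets with the same covering densities.

### 6.1. The case $st\le1$

After a dilation we may assume $s,t\le1$. It suffices to find $0\ne f\in\mathcal S(\mathbb R^d)$ with $\hat f=f$ that vanishes on
$$\Lambda=\Gamma=\{x:\ |x|^2\in\mathbb Z,\ |x|^2>d\}.$$
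This set has covering density $1$, and we can then take $g=0$. The construction follows [RV].

For $\operatorname{Im}\tau>0$, let
$$\vartheta(\tau)=\sum_{n\in\mathbb Z}e^{i\pi n^2\tau},\qquad\eta(\tau)=e^{i\pi\tau/12}\prod_{n\ge1}(1-e^{2\pi in\tau}),\qquad\psi=\vartheta^{\,4+11d}\,\eta^{-12d}.$$
Both $\vartheta$ and $\eta$ are multiplied by $(\tau/i)^{1/2}$ under $\tau\mapsto-1/\tau$. Hence
$$\psi(-1/\tau)=(\tau/i)^{2-d/2}\psi(\tau),\qquad\psi(\tau)=\sum_{n\ge-d}c_ne^{i\pi n\tau},\quad c_{-d}=1.\tag{13}$$
We also use the classical identities
$$\vartheta(\pm1-1/w)=(w/i)^{1/2}\sum_{n\in\mathbb Z}e^{i\pi(n+1/2)^2w},\qquad|\eta(\pm1-1/w)|=|w|^{1/2}|\eta(w)|.$$
They give
$$|\psi(\pm1-1/w)|\lesssim|w|^{2-d/2}e^{-\pi(1+7d/4)\operatorname{Im}w}\qquad(\operatorname{Im}w\ge1).$$
If $\tau=\pm1-1/w$ tends to $\pm1$ within $\Omega=\{|\tau|\ge1,\ |\operatorname{Re}\tau|\le1\}$, then $|\operatorname{Re}w|\le\frac12$ and $\operatorname{Im}w\sim1/\operatorname{Im}\tau$. So $\psi(\tau)=O(e^{-1/\operatorname{Im}\tau})$ there.

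Define
$$f(x)=\frac12\int_{-1}^1\psi(\tau)e^{i\pi\tau|x|^2}\,d\tau,$$
where the integral is along the upper unit semicircle. On this arc, each Schwartz seminorm of $e^{i\pi\tau|x|^2}$ is bounded by a power of $1/\operatorname{Im}\tau$, up to a constant. Hence $f\in\mathcal S$.

The Fourier transform of $e^{i\pi\tau|x|^2}$ is $(\tau/i)^{-d/2}e^{-i\pi|\xi|^2/\tau}$. The substitution $\tau=-1/w$ reverses the semicircle. By (13), it turns $\psi(\tau)(\tau/i)^{-d/2}\,d\tau$ into $-\psi(w)\,dw$. Thus $\hat f=f$.

If $|x|^2=n$ is an integer, the integrand is $2$-periodic. Deform the path within $\Omega$ to the polygon with vertices $-1,\ -1+2i,\ 1+2i,\ 1$. The vertical sides cancel, and the horizontal side gives $f(x)=c_{-n}$. This equals $1$ for $n=d$ and $0$ for $n>d$, as required.

### 6.2. The case $\min(bs,at)\le\Theta(ab)$

By symmetry, assume $bs\le\Theta(ab)$. Take $\Gamma=S_t$. For $0<\alpha<1/b$, put $\kappa=\sqrt{\alpha(1/b-\alpha)}$ and define the Schwartz functions
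$$U(x)=e^{-\pi\alpha|x|^2}\cos(\pi\kappa|x|^2),$$
$$V(x)=e^{-\pi\alpha|x|^2}\,\frac{\sin(\pi\kappa|x|^2)}{|x|^2}=\frac\pi2\int_{-\kappa}^\kappa e^{-\pi(\alpha+ih)|x|^2}\,dh,\qquad W(x)=x_1V(x).$$
Since $\alpha^2+\kappa^2=\alpha/b$, there is $c>0$ such that
$$\operatorname{Re}\frac1{\alpha+ih}=\frac\alpha{\alpha^2+h^2}\ge b+c(\kappa-|h|)\qquad(|h|\le\kappa).$$
Taking Fourier transforms of the Gaussians and integrating in $h$, we get
$$|\hat U(\xi)|+(1+|\xi|)^2|\hat V(\xi)|+(1+|\xi|)|\hat W(\xi)|\lesssim e^{-\pi b|\xi|^2}.$$
So $U,V,W\in E(\alpha,b)$.

The functions $U,V$ are real and even, and $W$ is real and odd. Therefore $\hat U,\hat V$ are real and $\hat W$ is purely imaginary. It follows that
$$|\hat U+\hat W|\equiv|\hat U-\hat W|,\qquad|\hat V+\hat W|\equiv|\hat V-\hat W|.\tag{14}$$

**Suppose $ab\le\frac{2+\sqrt3}4$.** Choose $\alpha=\max(a,\frac1{2b})$, so that $2\kappa=\Theta(ab)/b\ge s$. Let
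$$f=U+W,\qquad g=U-W,\qquad\Lambda=S_{2\kappa}.$$
Then $f,g\in E(a,b)$, and $|\hat f|\equiv|\hat g|$ by (14). Moreover,
$$|f|^2-|g|^2=4UW=2x_1e^{-2\pi\alpha|x|^2}\,\frac{\sin(2\pi\kappa|x|^2)}{|x|^2}$$
vanishes on $\Lambda$ but not identically.

**Suppose $ab>\frac{2+\sqrt3}4$.** Choose $\alpha=\frac1{2b}$, so that $\kappa=\frac1{2b}=\Theta(ab)/b\ge s$. Let
$$f=(1+x_1)V,\qquad g=(1-x_1)V,\qquad\Lambda=S_\kappa.$$
Both functions vanish on $\Lambda$. By (14), $|\hat f|\equiv|\hat g|\lesssim e^{-\pi b|\xi|^2}$. So (1) and the two sampled identities hold, but $|f|\not\equiv|g|$.

This completes the proof of Theorem 1. ∎

**Remark.** In the last example, $g$ has the required decay on $\Lambda$ but does not belong to $E(a,b)$. Under the stronger hypothesis $g\in E(a,b)$, condition (2) remains optimal when $ab\le\frac{2+\sqrt3}4$, and also in the symmetric setting of Corollary 2. We do not claim that it is optimal under that hypothesis for the remaining parameters.
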